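\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\boldsymbol\xi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ind}{\operatorname{ind}}

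\title{Logarithms of algebraic numbers: irrationality measures\\
with moving arguments and algebraic coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
G.~V.~Chudnovsky proved that $\mu(\log a)\le r(a)+2$ for each real algebraic $a>0$, $a\ne1$,
where $r(a)$ is the rank of the group of conjugate ratios of $a$. We make this theorem uniform
in $a$. If $a$ ranges over a finitely generated group of rank $n$ and $0<\eps\le1$, then
\[
 |\log a-p/q|\ \ge\ q^{-r(a)-2-\eps}\,h(a)^{-n(r(a)+2)^2/\eps}
\]
for all but finitely many triples $(a,p,q)$; here $h(a)\ge1$ is the logarithmic height. So all
but finitely many members of the group have a completely explicit irrationality measure. We
deduce this from a lower bound, in terms of two heights, for linear forms in logarithms with a
constant term over any number field. The same bound extends Chudnovsky's theorem to all linear
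combinations of logarithms with algebraic coefficients. For instance $\mu(\alpha\pi)=2$ and
$\mu(\alpha\log2)\le3$ for every real algebraic $\alpha\ne0$, whatever its degree. We do not
lower the bound $r(a)+2$ for an individual number $\log a$.
\end{abstract}

\section{Introduction}

The irrationality exponent $\mu(\xi)$ of a real irrational number $\xi$ is the supremum of the
$\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many rational solutions. For algebraic
$a\ne0$, write $r(a)$ for the rank of the multiplicative group generated by the quotients of the
conjugates of $a$, and $h(a)$ for the maximum of $1$ and the absolute logarithmic Weil height
of $a$.

The main theorem of \cite{G} is the inequality $\mu(\log a)\le r(a)+2$ for positive $a\ne1$. It
concerns one number at a time, and gives no information on how the size of the exceptional
fractions depends on $a$. Our first theorem supplies this information.

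\begin{theorem}\label{thm:main}
Let $\mathcal G$ be a finitely generated group of positive real algebraic numbers, of rank
$n\ge1$, and let $0<\eps\le1$. Then
\begin{equation}\label{eq:main}
 \Bigl|\log a-\frac pq\Bigr|\ \ge\ q^{-r(a)-2-\eps}\;h(a)^{-n(r(a)+2)^2/\eps}
\end{equation}
for all but finitely many triples $(a,p,q)$ with $a\in\mathcal G\setminus\{1\}$, $p,q\in\Z$,
$q\ge1$.
\end{theorem}

Fixing $a$ gives the theorem of \cite{G}. For all but finitely many $a\in\mathcal G$,
inequality \eqref{eq:main} holds for \emph{every} fraction. For these $a$, each solution of
$|\log a-p/q|<q^{-r(a)-2-2\eps}$ has $q<h(a)^{n(r(a)+2)^2/\eps^2}$, a bound polynomial in the
logarithmic height. A power of $h(a)$ is necessary in \eqref{eq:main}: by Dirichlet's theorem
$|\log a-p|\ll h(a)^{-n}$ for infinitely many $a\in\mathcal G$ and suitable $p\in\Z$.

To state the general result, let $\Qb\subset\C$. A \emph{logarithmic number} is a number
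\[
 \xi=\beta_0+\beta_1\lambda_1+\dots+\beta_s\lambda_s,\qquad\beta_l\in\Qb,\quad
 \alpha_l=e^{\lambda_l}\in\Qb^\times .
\]
Its \emph{symbol} is
\[
 [\xi]=\Bigl(\beta_0,\ \sum_{l\ge1}\beta_l\otimes\alpha_l\Bigr)\in
 \mathcal S=\Qb\oplus(\Qb\otimes_\Z\Qb^\times).
\]
The symbol depends only on $\xi$, and it vanishes exactly when $\xi\in\Qb\pi$
(Lemma~\ref{lem:symbol}). The group $\Gal(\Qb/\Q)$ acts on $\mathcal S$ by acting on all the
$\beta_l$ and $\alpha_l$. For a number field $K\subset\C$ put
\[
 r_K(\xi)=\dim_{\Qb}\operatorname{span}\{\sigma[\xi]-[\xi]:\ \sigma\in\Gal(\Qb/K)\}.
\]
For a tuple $\bx=(\xi_1,\dots,\xi_n)$ define $r_K(\bx)$ by the same formula in $\mathcal S^n$.
Then $r_\Q(\log a)=r(a)$.

We write $\|\cdot\|$ for the maximum norm. For a non-zero vector $x$ over $K$, whose coordinates
generate the fractional ideal $\mathfrak a$, the projective height is
$H_K(x)=(\mathrm N\mathfrak a)^{-1}\prod_{\tau:K\to\C}\|\tau x\|$. Put $d_\infty=1$ if
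$K\subset\R$, and $d_\infty=2$ otherwise.

\begin{theorem}\label{thm:general}
Let $K\subset\C$ be a number field, $\xi_1,\dots,\xi_n$ logarithmic numbers, $k\ge0$ an integer
and $\eps>0$. Put $\kappa=(k+n)/(k+1)$. There is $C_0>0$ with the following property. Let
$x=(x_0,\dots,x_n)\in K^{n+1}$, and suppose that
\[
 x'=(x_1,\dots,x_n)\ne0,\qquad\Lambda=x_0+x_1\xi_1+\dots+x_n\xi_n\notin\Qb\pi .
\]
Then
\begin{equation}\label{eq:general}
 \Bigl(\frac{|\Lambda|}{\|x\|}\Bigr)^{d_\infty}\ge C_0\bigl(H_K(x)H_K(x')^k\bigr)^{-E-\eps},
 \qquad E=1+\kappa+\min\{\kappa\,r_K(\Lambda),\ r_K(\bx)\}.
\end{equation}
\end{theorem}

As $k\to\infty$, $E$ tends to $r_K(\Lambda)+2$. Thus, when the direction $x'$ has small height
compared with $x$, the number $n$ of terms disappears from the exponent.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g_1,\dots,g_n$ be a basis of $\mathcal G$ and $a=\prod g_i^{b_i}\ne1$. The Weil height
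defines a norm on $\mathcal G\otimes\R$, so $\|b\|\ll h(a)$. We may assume $|\log a-p/q|\le1$.
By Lemma~\ref{lem:symbol}, $r=r(a)$ takes finitely many values, and we fix one. Apply
Theorem~\ref{thm:general} with $K=\Q$, $\xi_i=\log g_i$ and $x=(-p,qb_1,\dots,qb_n)$. The symbol
of $\Lambda=q\log a-p$ is not zero. Moreover $\|x\|\ge q\|b\|$, $H_\Q(x)\ll q\|b\|$,
$H_\Q(x')\le\|b\|$ and $E\le1+(r+1)\kappa$. So for every $k\ge0$ and $\eps'>0$
\begin{equation}\label{eq:hybrid}
 \Bigl|\log a-\frac pq\Bigr|\ \gg\ q^{-r-2-\frac{(r+1)(n-1)}{k+1}-\eps'}\;
 h(a)^{-(r+2)k-(r+1)n-\eps'},
\end{equation}
with a constant depending only on $\mathcal G,k,\eps'$. Take $k=\lfloor(r+1)(n-1)/\eps\rfloor$.
Then
\[
 \frac{(r+1)(n-1)}{k+1}<\eps,\qquad
 (r+2)k+(r+1)n\le\frac{n(r+1)(r+3)}\eps<\frac{n(r+2)^2}\eps .
\]
For small $\eps'$, \eqref{eq:hybrid} therefore implies \eqref{eq:main} as soon as $q\,h(a)$ is
large. Only finitely many triples remain.
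\end{proof}

\begin{corollary}\label{cor:main}
Let $\alpha\ne0$ and $\beta$ be real algebraic numbers, $b>0$ a rational number, and $\eps>0$.
\begin{enumerate}
\item Every real irrational logarithmic number satisfies $2\le\mu(\xi)\le r_\Q(\xi)+2$.
\item $\mu(\alpha\pi+\log b)=2$. For instance
$\mu(\sqrt[3]2\,\pi)=\mu\bigl((1+\sqrt2)\pi+\log2\bigr)=2$.
\item $\mu(\alpha\pi+\beta)\le3$, and $\mu(\alpha\log b)\le3$ if $b\ne1$. Also
$\mu(\arctan\alpha)\le[\Q(\alpha):\Q]+1$.
\item Let $K\subset\C$ be a number field, $\lambda\ne0$ and $e^\lambda\in K$. Then
$|\lambda-x|^{d_\infty}\gg H_K(1,x)^{-2-\eps}$ for $x\in K$.
\item Let $a_1,\dots,a_n$ be multiplicatively independent positive algebraic numbers generating a
field of degree $d$, and let $r=r_\Q(\log a_1,\dots,\log a_n)$. Then $r\le d-1$, and
\[
 |x_0+x_1\log a_1+\dots+x_n\log a_n|\gg\|x\|^{-n-r-\eps}\qquad(x\in\Z^{n+1},\ x\ne0).
\]
\end{enumerate}
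\end{corollary}

\begin{proof}
(1) Take $n=1$, $k=0$, $K=\Q$ in Theorem~\ref{thm:general}. At most one algebraic $x$ has
$\xi-x\in\Qb\pi$. The lower bound is Dirichlet's.

The numbers in (2) and (3) are transcendental by Baker's theorem, so (1) applies. In (2) the
symbol is $(0,1\otimes b)$, which is Galois invariant. The conjugates of $(\beta,0)$ lie on one
line of $\mathcal S$, and so do those of $(0,\alpha\otimes b)$. The conjugate by $\sigma$ of
$[\arctan\alpha]$ is $\bigl(0,\frac1{2i}\otimes\frac{1+i\sigma\alpha}{1-i\sigma\alpha}\bigr)$
for both values of $\sigma(i)$, so there are at most $[\Q(\alpha):\Q]$ conjugates.

Part (4) is the case $n=1$, $r_K(\lambda)=0$. Part (5) is the case $k=0$, $K=\Q$, together with
Lemma~\ref{lem:symbol}.
\end{proof}

One expects $\mu(\log a)=2$ for all positive algebraic $a\ne1$. We have not proved this, and for
a fixed $a$ our exponent is that of \cite{G}; see Remark~\ref{rem:open}. The constant $C_0$ and
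the finite exceptional set of Theorem~\ref{thm:main} are not effective.

\paragraph{Relation to earlier work.}
The theory of linear forms in logarithms \cite[Theorem~3.1]{Ba} gives an effective bound
$|\log a-p/q|\gg(q\,h(a))^{-C}$ on $\mathcal G$, with a large $C$ depending on the heights and
degrees of the generators. Exponents independent of these heights come from OpenAI's proof of
$\mu(\pi)=2$ \cite{OAI}, which combines Laurent's interpolation determinants with separated
weights as in Roth's theorem. It was extended to logarithms of rational numbers in \cite{LJZ,L}.

For groups of rational numbers, the case $k=0$ of \eqref{eq:hybrid} follows from the main theorem
of \cite{C}. There the exponent of $q$ is $n+1+\eps$, against $2+\eps$ in \eqref{eq:main}.
Homogeneous forms in logarithms of algebraic numbers are the subject of \cite{CC}, which leaves
aside the forms with a constant term of Corollary~\ref{cor:main}(5). As for algebraic
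coefficients, \cite{L} proves $\mu(\pi/\sqrt D)=2$ for rational $D>0$. More generally it gives
the bound $2d/s$ for an algebraic multiple of a logarithm when $s$ of the $d$ embeddings match.
The bounds $2$ and $3$ in Corollary~\ref{cor:main} need no matching condition.

Our proof follows the scheme of these papers. The route from a curve inequality to
interpolation, and the truncation of the logarithm, come from \cite{OAI,L}. Tori of any dimension
are treated in \cite{C}, for rational slopes in general position. Our slopes are algebraic and
may all be proportional, so we prove the interpolation theorem we need in full. Generating the
centers by all conjugates is the idea of \cite{G}. Multiplying by all monomials of a high degree
in the moving coefficients is Steinmetz's device from Nevanlinna theory \cite{St}. For algebraic
moving targets, Roth's theorem and the subspace theorem are due to Vojta \cite{V} and to Ru and
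Vojta \cite{RV}, and we borrow their passage to a coherent subsequence. Unlike \cite{G}, this
paper has not been formally verified.

\paragraph{The idea.}
Write $\Lambda=b_0+\sum b_l\lambda_l$, where the $b_l$ are linear forms in $x$ over a number
field $L$, and only $b_0$ involves $x_0$. Let $R_k$ be the module of forms of degree $k$ in $x'$
with coefficients in the ring of integers of $L$. We work on the torus whose lattice of
cocharacters is $R_{k+1}$. Evaluation at $x'$ is a linear form on its Lie algebra. For
\emph{every} $f\in R_k$, the smallness of $f(x')\Lambda$ says that the point
\[
 \Bigl(\sum_{l\ge1}fb_l\otimes\alpha_l,\ -(fb_0)(x)\Bigr)
\]
lies near the graph of that linear form. The torus part of this point does not depend on $x$.
Hence approximations to \emph{different} numbers can be used in one determinant. The torus
becomes large, but so does the group of useful centers, and only the ratio of the two ranks
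enters the exponent. This ratio is at most $\kappa$.

\section{Ranks}\label{sec:ranks}

\begin{lemma}\label{lem:symbol}
The symbol is a well-defined $\Qb$-linear map with kernel $\Qb\pi$. We have $r_\Q(\log a)=r(a)$,
and $r_K(\Lambda)\le r_K(\bx)$ in the notation of Theorem~\ref{thm:general}. If a number field
$F\supset K$ contains all the $\beta_l$ and $\alpha_l$ occurring in $\bx$, then
$r_K(\bx)\le[F:K]-1$.
\end{lemma}

\begin{proof}
Let $\mathcal L=\exp^{-1}(\Qb^\times)$. Baker's theorem \cite[Theorem~2.1]{Ba} states that
$\Qb\oplus(\Qb\otimes\mathcal L)\to\C$ is injective. Tensoring the exact sequence
$0\to2\pi i\Z\to\mathcal L\to\Qb^\times\to1$ with $\Qb$ gives the first assertion. Next,
$\sigma[\log a]-[\log a]=(0,1\otimes(\sigma a/a))$, and these vectors span a space of dimension
$r(a)$. For $\sigma$ fixing $K$ we have
$\sigma[\Lambda]-[\Lambda]=\sum_{i\ge1}x_i(\sigma[\xi_i]-[\xi_i])$, whence
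$r_K(\Lambda)\le r_K(\bx)$. Finally, the tuple of symbols has at most $[F:K]$ conjugates
over $K$.
\end{proof}

The next lemma is a weak form of Macaulay's bound for Hilbert functions.

\begin{lemma}\label{lem:hilbert}
Let $x_1,\dots,x_n$ lie in a commutative algebra over a field, and let $n_k$ be the dimension of
the span of the monomials of degree $k$ in them. Then $(k+1)n_{k+1}\le(k+n)n_k$.
\end{lemma}

\begin{proof}
Call an exponent vector $e$ standard if $x^e$ is not a linear combination of lexicographically
smaller monomials of the same degree. There are $n_k$ standard vectors of degree $k$, and
lowering a positive entry of a standard vector leaves it standard. Give the pair $(e,i)$, with
$e$ standard of degree $k$ and $1\le i\le n$, the weight $e_i+1$. The total weight is $(k+n)n_k$.
A standard $e'$ of degree $k+1$ arises, by raising the $i$-th entry, from one such pair for each
$i$ with $e'_i>0$. These pairs have total weight $\sum e'_i=k+1$.
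\end{proof}

\section{Interpolation}\label{sec:interp}

Fix $N,m\ge1$ and put $m'=N+m$. On $\G=(\C^\times)^N\times\C^m$ we use the coordinates
$(T_1,\dots,T_{m'})=(Y_1,\dots,Y_N,X_1,\dots,X_m)$. Given positive integers $v_0,w_0,\dots,w_m$
and a rational $\theta\in(0,1)$, define two vectors of length $m'$:
\[
 W=(w_0,\dots,w_0,w_1,\dots,w_m),\qquad V=(v_0,\dots,v_0,w_1/\theta,\dots,w_m/\theta).
\]
For a multi-index, $|\cdot|$ is the sum of the entries, and $w\cdot\gamma=\sum_{j\ge1}w_j\gamma_j$.
Let $\mathcal P(H)$ be spanned by the monomials $Y^hX^\gamma$ with non-negative exponents and
$w_0|h|+w\cdot\gamma\le H$. Give the variables $(t_1,\dots,t_N,u_1,\dots,u_m)$ the weights $V$,
and let $\mathcal J(H)$ be the quotient of $\C[[t,u]]$ by the ideal generated by the monomials of
weight at least $H$. Operations such as $y(1+t)$ and $\log(1+t)$ are taken coordinatewise.

\begin{theorem}\label{thm:interp}
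Let $Z\ge1$, and assume that
\begin{gather}
 \theta\le\frac{m'}{m'+1},\qquad\frac{w_0}{v_0}>N{m'}^2,\qquad
 8Z\Bigl(\frac{w_0}{v_0}\Bigr)^N\theta^m\le1,\label{eq:volume}\\
 w_j>m'!\,({m'}^2/\theta)^{m'}\,w_{j-1}\qquad(1\le j\le m).\label{eq:sep}
\end{gather}
Let $\bq_1,\dots,\bq_m\in\C^N$, and let $(y_c,p_{c1},\dots,p_{cm})\in\G$ be $Z$ centers. Suppose
that for each $j$
\begin{enumerate}
\item[(i)] $\bq_j\cdot h\ne0$ for all non-zero $h\in\Z^N$ of Euclidean length at most
$\rho:=2ZN^2w_0/v_0$;
\item[(ii)] the $Z$ pairs $(y_c,p_{cj})$ are distinct.
\end{enumerate}
Then there are arbitrarily large integers $H$ for which the following map is onto:
\[
 \mathcal P(H)\to\bigoplus_c\mathcal J(H),\qquad
 P\mapsto\Bigl(P\bigl(y_c(1+t),\,(p_{cj}+\bq_j\cdot\log(1+t)+u_j)_j\bigr)\Bigr)_c .
\]
\end{theorem}

We keep these hypotheses throughout the section. The forms
\[
 \omega_i=dY_i/Y_i\quad(i\le N),\qquad\omega_{N+j}=dX_j-\bq_j\cdot(\omega_1,\dots,\omega_N)
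\]
are dual to the commuting vector fields $D_i=Y_i\partial_{Y_i}+\sum_jq_{ji}\partial_{X_j}$ and
$D_{N+j}=\partial_{X_j}$, which preserve $\mathcal P(H)$. For $\zeta=(y,p)\in\G$ put
\[
 \ind_\zeta P=\min\{V\cdot\alpha:\ D^\alpha P(\zeta)\ne0\}.
\]
In the chart $(z,u)\mapsto(ye^z,(p_j+\bq_j\cdot z+u_j)_j)$ the $D_i$ are the partial derivatives,
and $t_i=e^{z_i}-1$ is $z_i$ times a unit. So $\ind_\zeta P$ is also the least weight of a monomial
in the expansion of $P$ in $(t,u)$. Clearly $\ind_\zeta D^\alpha P\ge\ind_\zeta P-V\cdot\alpha$.

We begin with a multiplicity estimate of the kind used in Philippon's zero estimates and in
Faltings' product theorem.

\begin{lemma}\label{lem:mult}
Let $\mathcal Z$ be an irreducible component, of codimension $e\ge1$, of the common zero set in
$\G$ of a family $\mathcal F\subset\mathcal P(H)$. Suppose that $\ind_\zeta P\ge H/{m'}^2$ for all
$P\in\mathcal F$ and $\zeta\in\mathcal Z$. Let $I,J$ be sets of $e$ indices such that both
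$(dT_i)_{i\notin I}$ and $(\omega_i)_{i\notin J}$ are bases of the space of rational $1$-forms on
$\mathcal Z$ over $\C(\mathcal Z)$. Then
\[
 \prod_{i\in I}W_i\le e!\,{m'}^{2e}\prod_{i\in J}V_i .
\]
\end{lemma}

\begin{proof}
Choose a smooth point $\zeta$ of $\mathcal Z$, on no other component, at which both families are
bases of the cotangent space. The fields $D_i$, $i\in J$, are then transversal to $\mathcal Z$.
Flowing from the points of $\mathcal Z$ along them, for times $s=(s_i)_{i\in J}$, identifies a
neighborhood of $\zeta$ with an open subset of $\mathcal Z\times\C^J$. By the hypothesis on the
index, $\mathcal F$ lies in the ideal generated by the $s^\alpha$ with $V\cdot\alpha\ge H/{m'}^2$.

The slice $S=\{T_i=T_i(\zeta),\ i\notin I\}$ is transversal to $\mathcal Z=\{s=0\}$ at $\zeta$.
Hence the $s_i$ are local coordinates on $S$, and $\zeta$ is an isolated common zero on $S$ of $e$
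general linear combinations of $\mathcal F$. Its multiplicity is at least
\[
 \#\{\alpha\in\Z_{\ge0}^J:\ V\cdot\alpha<H/{m'}^2\}\ \ge\
 \frac{H^e}{e!\,{m'}^{2e}\prod_{i\in J}V_i}.
\]
Now substitute $T_i=T_i(\zeta)+(T_i')^{W_i}$ for $i\in I$. This multiplies the multiplicity by
$\prod_{i\in I}W_i$, and produces $e$ polynomials of degree at most $H$ in the $e$ variables
$T_i'$. By B\'ezout's inequality the new multiplicity is at most $H^e$.
\end{proof}

Let $\mathcal C\subset\G$ be an irreducible curve, and let $\wp$ run over the points of its smooth
complete model. Put
\[
 \deg\mathcal C=\sum_\wp\max\Bigl(0,\max_i\frac{-\ord_\wp T_i}{W_i}\Bigr).
\]
If $\wp$ lies over a center, with local coordinates $(t,u)$ as above, put
\[
 m_\wp=\min\Bigl(\min_i\frac{\ord_\wp t_i}{v_0},\ \min_j\frac{\theta\ord_\wp u_j}{w_j}\Bigr).
\]
For all other $\wp$ put $m_\wp=0$.

\begin{lemma}[Curve inequality]\label{lem:curve}
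$(1+1/m')\sum_\wp m_\wp\le\deg\mathcal C$.
\end{lemma}

\begin{proof}
Suppose that the inequality fails.

\emph{An auxiliary polynomial.} Impose on $P\in\mathcal P(H)$ index at least $(1+2/m')H$ at every
center. As $H\to\infty$, the number of conditions divided by $\dim\mathcal P(H)$ tends to
$(1+2/m')^{m'}Z(w_0/v_0)^N\theta^m$, which is less than $1$ by \eqref{eq:volume}. So there is a
solution $P\ne0$ for some $H$. If $V\cdot\alpha\le H/m'$, then on $\mathcal C$ the function
$D^\alpha P$ has at least $(1+1/m')H\sum m_\wp$ zeros and at most $H\deg\mathcal C$ poles. It
therefore vanishes on $\mathcal C$.

For $0\le l\le m'$ let $\mathcal Z_l$ be the common zero set of the $D^\alpha P$ with
$V\cdot\alpha\le lH/{m'}^2$. Then
$\mathcal C\subset\mathcal Z_{m'}\subset\dots\subset\mathcal Z_0\ne\G$. Choose a nested chain of
irreducible components of these sets containing $\mathcal C$. Two consecutive members have the
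same dimension and so coincide. This gives a component $\mathcal Z\supset\mathcal C$ of some
$\mathcal Z_l$ which lies in $\mathcal Z_{l+1}$. Lemma~\ref{lem:mult} applies to it, with the
family defining $\mathcal Z_l$.

\emph{Some $\omega_{N+j}$ vanishes on $\mathcal Z$.} Let $I$ be the set of $i$ such that, on
$\mathcal Z$, the form $dT_i$ lies in the span of $dT_1,\dots,dT_{i-1}$. For each $i$ the forms
$dT_1,\dots,dT_i$ and $\omega_1,\dots,\omega_i$ have the same span. So $J=I$ is allowed in
Lemma~\ref{lem:mult}. If $I\subset\{1,\dots,N\}$, the lemma gives
$(w_0/v_0)^e\le e!\,{m'}^{2e}\le(N{m'}^2)^e$, contrary to \eqref{eq:volume}. Hence $I$ contains an
index $N+j$.

On $\mathcal Z$ the form $\omega_{N+j}$ is a combination of the $\omega_i$ with $i<N+j$,
$i\notin I$. If some $\omega_i$ occurred with a non-zero coefficient, then
$J=(I\setminus\{N+j\})\cup\{i\}$ would also be allowed. We have $V\le W/\theta$ entrywise and
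$W_i\le w_{j-1}$. The lemma would thus give $w_j\le e!\,({m'}^2/\theta)^ew_{j-1}$, contrary to
\eqref{eq:sep}. So on $\mathcal Z$
\[
 dX_j=\sum_iq_{ji}\,dY_i/Y_i .
\]

On a normal projective model of $\mathcal Z$ the right side has at most simple poles. Hence $X_j$
has no pole and is constant. Taking residues, we see that the vector of orders of $Y$ along any
prime divisor lies in the saturated lattice $\mathcal K=\{h\in\Z^N:\bq_j\cdot h=0\}$. So for each
$\chi\in\Z^N$ orthogonal to $\mathcal K$, the function $Y^\chi$ has no zero or pole, and is
constant on $\mathcal Z$. Restricting to $\mathcal C$, we find that $X_j$ is constant on
$\mathcal C$ and that $\ord_\wp Y\in\mathcal K$ for all $\wp$.

\emph{The case of constant $Y$.} If $Y$ is constant on $\mathcal C$, then by (ii) the curve
contains only one center $c$, and $u_i=X_i-p_{ci}$ on it. Some $X_i$ is not constant, and its
degree is at most $w_i\deg\mathcal C$. Hence $\sum m_\wp\le\theta\deg\mathcal C$. Since
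$(1+1/m')\theta\le1$, this is a contradiction.

\emph{The case of non-constant $Y$.} Let $\mathcal K'\subset\mathcal K$ be the lattice of integer
points in the real span of the vectors $\ord_\wp Y$. It is not zero, and by (i) its minimum
exceeds $\rho$. By Minkowski's first theorem, the product of the minima of $\mathcal K'$ and of
its dual is at most $N$. As $\mathcal K'$ is saturated, a shortest dual vector extends to some
$\chi\in\Z^N$. Then $Y^\chi$ is not constant on $\mathcal C$, and
\[
 \deg Y^\chi=\frac12\sum_\wp|\chi\cdot\ord_\wp Y|\le\frac N{2\rho}\sum_{i,\wp}|\ord_\wp Y_i|
 \le\frac{N^2w_0}\rho\deg\mathcal C=\frac{v_0}{2Z}\deg\mathcal C .
\]
At a point $\wp$ over the center $c$ we have $\ord_\wp(Y^\chi-y_c^\chi)\ge v_0m_\wp$. Summing over
these points, and then over the $Z$ centers, gives $\sum m_\wp\le\frac12\deg\mathcal C$. This is
again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
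Choose an integer $H_0\ge1$ such that all $H_0/W_i$ and $H_0/V_i$ are integers. Embed $\C^{m'}$ in
projective space by the monomials of $\mathcal P(H_0)$. Let $\mathcal X$ be the closure and
$\mathcal A$ its hyperplane class. Let $\mathcal I$ be the ideal sheaf of finite colength which
is trivial away from the centers, and whose completion at each center is generated by the
$t_i^{H_0/v_0}$ and the $u_j^{\theta H_0/w_j}$. Let $\varpi:\mathcal X'\to\mathcal X$ be its
blow-up, with exceptional Cartier divisor $\mathcal E$.

The strict transform of a curve $\mathcal C$ through a center has degree $H_0\deg\mathcal C$ on
$\varpi^*\mathcal A$ and degree $H_0\sum m_\wp$ on $\mathcal E$. The other non-contracted curves
miss $\mathcal E$, and $-\mathcal E$ is positive on contracted curves. So
$\varpi^*\mathcal A-(1+1/m')\mathcal E$ is nef by Lemma~\ref{lem:curve}. Since
$\varpi^*\mathcal A-\delta\mathcal E$ is ample for small $\delta>0$, the convex combination
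$\varpi^*\mathcal A-\mathcal E$ is ample \cite[Corollary~1.4.10]{Laz}.

For large $l$ we have $\varpi_*\OO(-l\mathcal E)=\mathcal I^l$, and the higher direct images
vanish; see \cite[Lemma~5.4.24]{Laz}. Serre's vanishing theorem on $\mathcal X'$ now gives
$H^1(\mathcal X,\mathcal I^l(l\mathcal A))=0$ for large $l$. So the sections of $l\mathcal A$ map
onto $\OO_{\mathcal X}/\mathcal I^l$. For large $l$ these sections are restrictions of forms of
degree $l$, and thus belong to $\mathcal P(lH_0)$. Finally, at each center $\mathcal I^l$ is
generated by monomials of weight $lH_0$. We may therefore take $H=lH_0$.
\end{proof}

\section{The centers}\label{sec:centers}

Let $L\subset\C$ be a finite Galois extension of $\Q$, of degree $d_L$, with ring of integers
$\OO_L$. We identify its embeddings with the elements of $\Sigma=\Gal(L/\Q)$.

\begin{definition}\label{def:supply}
Let $N,\ell,g\ge1$, $\nu>0$ and $\Sigma_0\subset\Sigma$. A \emph{moving supply} of type
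$(N,\ell,g)$ and exponent $\nu$ at $\Sigma_0$ consists of
\begin{itemize}
\item a homomorphism $y:\Z^\ell\to(L^\times)^N$;
\item for each $\tau\in\Sigma_0$, a subgroup $U_\tau\subset\Z^\ell$ of rank $g$ and a homomorphism
$z_\tau:U_\tau\to\C^N$ with $\exp z_\tau(c)=\tau y(c)$;
\item sequences $\bq_j\in\OO_L^N$, $\bp_j\in\OO_L^\ell$, and positive integers $w_j\to\infty$.
\end{itemize}
These are required to satisfy the following conditions, for some constant $c_0$.
\begin{enumerate}
\item[(S1)] $\|\tau\bq_j\|,\|\tau\bp_j\|\le e^{w_j}$ for all $\tau\in\Sigma$.
\item[(S2)] $|\tau\bq_j\cdot z_\tau(c)-\tau\bp_j\cdot c|\le c_0\|c\|e^{(1-\nu)w_j}$ for all
$\tau\in\Sigma_0$ and $c\in U_\tau$.
\item[(S3)] For each non-zero $h\in\Z^N$, we have $\bq_j\cdot h\ne0$ for all large $j$. For each
non-zero $c\in\ker y$, we have $\bp_j\cdot c\ne0$ for all large $j$.
\end{enumerate}
Its \emph{strength} is $\nu|\Sigma_0|/d_L$.
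\end{definition}

\begin{proposition}\label{prop:supply}
If Theorem~\ref{thm:general} is false, then there is a moving supply whose type $(N,\ell,g)$ is
such that its strength exceeds $(N+\ell)/g$.
\end{proposition}

\begin{proof}
There is a sequence of admissible vectors $x^{(j)}$, with linear forms $\Lambda_j\ne0$, such that
\begin{equation}\label{eq:bad}
 \bigl(|\Lambda_j|/\|x^{(j)}\|\bigr)^{d_\infty}B_j^{E+\eps}\to0,\qquad
 B_j=H_K(x^{(j)})H_K(x'^{(j)})^k .
\end{equation}
The expression in \eqref{eq:bad} is positive and depends only on the projective point $x^{(j)}$.
So $B_j\to\infty$ by Northcott's theorem. Passing to a subsequence, we may assume that
$r=r_K(\Lambda_j)$, and hence $E$, is constant. Write
$\xi_i=\beta_{i0}+\sum_{l\ge1}\beta_{il}\lambda_l$ and $\alpha_l=e^{\lambda_l}$. Choose $L$
containing $K$ and all the $\beta_{il}$ and $\alpha_l$.

\emph{The ring of the sequence.} The ring $L[x_0,\dots,x_n]$ is countable. By a diagonal argument
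we may assume that each of its elements vanishes at $x^{(j)}$ either for all large $j$ or for
only finitely many $j$. Those of the first kind form a prime ideal. Let $\mathcal R$ be the
quotient domain. An element of $\mathcal R$ has a value at $x^{(j)}$ for large $j$, and this value
is eventually non-zero if the element is non-zero. We fix polynomial representatives of the
finitely many basis elements chosen below, and discard finitely many $j$ when necessary.

Let $R_k\subset\mathcal R$ be the $\OO_L$-module generated by the monomials of degree $k$ in
$x_1,\dots,x_n$. It is a free abelian group of rank $d_Ln_k$, where $n_k$ is the dimension of its
$L$-span. We have $n_k\ge1$, because $x'^{(j)}\ne0$. Put
\[
 g=d_Ln_k,\qquad N=d_Ln_{k+1}.
\]
Lemma~\ref{lem:hilbert} gives $N\le\kappa g$. Fix a $\Z$-basis $e_1,\dots,e_N$ of $R_{k+1}$. It
identifies $R_{k+1}\otimes_\Z L^\times$ with $(L^\times)^N$.

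\emph{The group of centers.} Let $D\ge1$ be an integer with all $D\beta_{il}\in\OO_L$. Put
\[
 b_0=D\Bigl(x_0+\sum_{i\ge1}\beta_{i0}x_i\Bigr),\qquad b_l=D\sum_{i\ge1}\beta_{il}x_i\quad(l\ge1),
\]
so that $D\Lambda=b_0+\sum_{l\ge1}b_l\lambda_l$. For $\sigma\in\Gal(L/K)$ let $b_l^\sigma$ be the
linear form with conjugated coefficients. Define a homomorphism
\[
 \psi_\sigma:R_k\to(R_{k+1}\otimes_\Z L^\times)\oplus\mathcal R,\qquad
 \psi_\sigma(f)=\Bigl(\sum_{l\ge1}fb_l^\sigma\otimes\sigma\alpha_l,\ -fb_0^\sigma\Bigr).
\]
The group $\Gamma=\sum_\sigma\psi_\sigma(R_k)$ is finitely generated. Multiplying $D$ by an integer
multiplies $\Gamma$ by that integer, so we may assume that $\Gamma$ is torsion-free. Identify it
with $\Z^\ell$. Let $y:\Gamma\to(L^\times)^N$ and $p:\Gamma\to\mathcal R$ be the two projections.

\emph{The rank of $\Gamma$.} Let $\Pi\subset L^\times$ be generated by all the $\sigma\alpha_l$,
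and let $\phi:\Pi\to\Z^{s'}$ be a surjection whose kernel is the torsion subgroup. Consider the
vectors of $s'+1$ linear forms
\[
 v_\sigma=\Bigl(b_0^\sigma,\ \sum_{l\ge1}b_l^\sigma\,\phi(\sigma\alpha_l)\Bigr).
\]
The value of $v_\sigma$ at $x^{(j)}$ is the coordinate vector of $D\sigma[\Lambda_j]$ in the
subspace $\Qb\oplus(\Qb\otimes\Pi)$ of $\mathcal S$. It is not zero, since
$\Lambda_j\notin\Qb\pi$. The homomorphism $c\mapsto(-p(c),(1\otimes\phi)y(c))$ from $\Gamma$ to
$\mathcal R^{s'+1}$ has torsion kernel, so it is injective. It sends $\psi_\sigma(f)$ to
$fv_\sigma$. Hence each $\psi_\sigma$ is injective, and
\[
 \Gamma\cong R_kv_{\rm id}+\Gamma_1,\qquad\Gamma_1=\sum_\sigma R_k(v_\sigma-v_{\rm id}).
\]
The forms in $v_\sigma-v_{\rm id}$ do not involve $x_0$, so $\Gamma_1\subset R_{k+1}^{s'+1}$.

We bound the rank of $\Gamma_1$ in two ways. First, the minors of order $r+1$ of the matrix
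$(v_\sigma-v_{\rm id})_\sigma$ vanish at every $x^{(j)}$. So its rank over the fraction field of
$\mathcal R$ is at most $r$, and the projection onto at most $r$ suitable coordinates is injective
on $\Gamma_1$. Thus $\Gamma_1$ has rank at most $rN$. Second, the coefficient of $x_i$ in
$v_\sigma-v_{\rm id}$ is the coordinate vector of $D(\sigma[\xi_i]-[\xi_i])$. So the vectors
$v_\sigma-v_{\rm id}$ span over $L$ a space of dimension at most $r_K(\bx)$, and $\Gamma_1$ has
rank at most $r_K(\bx)g$. Together these bounds give
\begin{equation}\label{eq:type}
 \frac{N+\ell}g\le\kappa+1+\min\{\kappa r,\ r_K(\bx)\}=E .
\end{equation}

\emph{(S1) and (S3).} Let $\mathbf v_j$ be the vector of the values at $x^{(j)}$ of all products
$x_if$, where $0\le i\le n$ and $f$ is a monomial of degree $k$ in $x'$. Then
$H_K(\mathbf v_j)=B_j$. Let $\mathfrak a_j$ be the fractional ideal generated by its entries.
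Minkowski's theorem, applied to the lattice $\mathfrak a_j^{-1}$, gives a non-zero
$\rho_j\in\mathfrak a_j^{-1}$ such that
\[
 |\tau\rho_j|\,\|\tau\mathbf v_j\|\ll B_j^{1/[K:\Q]}\qquad\text{for all }\tau .
\]
Define $\bq_j$ and $\bp_j$ by
\[
 \bq_j=\rho_j\bigl(e_i(x^{(j)})\bigr)_{i\le N},\qquad
 \bp_j\cdot c=\rho_j\,p(c)(x^{(j)})\quad\text{for $c$ in the basis of }\Gamma .
\]
Their entries are fixed $\OO_L$-linear combinations of the entries of $\rho_j\mathbf v_j$, which
are algebraic integers. So (S1) holds with positive integers $w_j=(\log B_j)/[K:\Q]+O(1)$.
Condition (S3) holds because $\sum h_ie_i\ne0$ in $\mathcal R$ for $h\ne0$, and $p(c)\ne0$ in
$\mathcal R$ for non-zero $c\in\ker y$.

\emph{(S2).} Let $\tau\in\Gal(L/K)$, and put $\sigma=\tau^{-1}$ and $U_\tau=\psi_\sigma(R_k)$. This
group has rank $g$. For $c=\psi_\sigma(f)$, let $h_l\in\Z^N$ be the coordinate vector of
$fb_l^\sigma\in R_{k+1}$, and put $z_\tau(c)=\sum_{l\ge1}\lambda_lh_l$. Then
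$\exp z_\tau(c)=\tau y(c)$, because $\tau\sigma\alpha_l=\alpha_l$.

Since $\tau$ fixes $\rho_j$ and $x^{(j)}$, we have $\tau(b_l^\sigma(x^{(j)}))=b_l(x^{(j)})$. For $f$
in a fixed basis of $R_k$ it follows that
\[
 \tau\bq_j\cdot z_\tau(c)-\tau\bp_j\cdot c=\rho_j\,\tau\bigl(f(x^{(j)})\bigr)\,D\Lambda_j .
\]
Moreover $|\rho_j\tau(f(x^{(j)}))|\,\|x^{(j)}\|\ll\|\rho_j\mathbf v_j\|\ll e^{w_j}$. By
\eqref{eq:bad} this proves (S2) on a basis of $U_\tau$, and hence on all of $U_\tau$, with
\[
 \nu=(E+\eps)[K:\Q]/d_\infty .
\]

If $K\subset\R$, take $\Sigma_0=\Gal(L/K)$. Otherwise adjoin the complex conjugates $\bar\tau$ of
these embeddings, which do not fix $K$, and put $U_{\bar\tau}=U_\tau$ and
$z_{\bar\tau}=\overline{z_\tau}$. In both cases $|\Sigma_0|/d_L=d_\infty/[K:\Q]$. So the strength is
$E+\eps$, and \eqref{eq:type} completes the proof.
\end{proof}

Theorem~\ref{thm:general} is thus reduced to the following statement, whose proof occupies
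Sections~\ref{sec:construction}--\ref{sec:end}.

\begin{theorem}\label{thm:supply}
A moving supply of type $(N,\ell,g)$ has strength at most $(N+\ell)/g$.
\end{theorem}

\section{The construction}\label{sec:construction}

Suppose that a moving supply has strength $\nu_0>(N+\ell)/g$. Since $g\le\ell$, we have $\nu_0>1$.
The constants $c_0,\dots,c_3$ below depend only on the supply.

\paragraph{Fixed parameters.}
Lemma~\ref{lem:params} provides a rational $\theta$ and real numbers $A$ and $C>1$ with
\begin{equation}\label{eq:P}
 0<\theta<A<1,\qquad C^{N+\ell}\theta<1,\qquad A<C^g\theta,\qquad
 g_0:=\nu_0(A-\theta)-(1-\theta)>0 .
\end{equation}

\paragraph{Dimension.}
For a large integer $m$, to be chosen in Section~\ref{sec:end}, let
\[
 Q=\lfloor C^m\rfloor,\qquad v_0=m,\qquad w_0=mQ,\qquad
 \mathcal B=\{0,\dots,Q-1\}^\ell,\qquad Z=Q^\ell .
\]
Since $w_0/v_0=Q$ and $C^{N+\ell}\theta<1$, conditions \eqref{eq:volume} hold for all large $m$.

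\paragraph{Approximations.}
Once $m$ is fixed, select $m$ terms of the supply one after another, and renumber them
$1,\dots,m$. To $c\in\mathcal B$ attach the center
\[
 \bigl(y(c),\ \bp_1\cdot c,\ \dots,\ \bp_m\cdot c\bigr).
\]
Hypotheses (i) and (ii) of Theorem~\ref{thm:interp} involve finitely many vectors $h$ and finitely
many differences of elements of $\mathcal B$. By (S3) they hold if all the terms are taken far
enough along the sequence. We can also arrange \eqref{eq:sep}, with $w_1$ as large as we wish.

\paragraph{Matrix and minor.}
The columns are the monomials $Y^hX^\gamma$ of $\mathcal P(H)$. The rows are the triples
$(c,s,\beta)$ with $c\in\mathcal B$ and $v_0|s|+w\cdot\beta/\theta<H$. The entry is the coefficient
\begin{equation}\label{eq:entry}
 [t^su^\beta]\ y(c)^h(1+t)^h\prod_{j=1}^m\bigl(\bp_j\cdot c+\bq_j\cdot\log(1+t)+u_j\bigr)^{\gamma_j}
 \ \in L .
\end{equation}
By Theorem~\ref{thm:interp}, the rows are linearly independent for an unbounded set of $H$. For
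such $H$ let $M$ be the number of rows and $\Delta\ne0$ a minor of order $M$. Put
\[
 \bar b=\frac1{MH}\sum_{\rm rows}w\cdot\beta\le\theta .
\]
All terms $o(1)$ refer to $H\to\infty$ with the other choices fixed. Counting lattice points in a
simplex gives
\begin{equation}\label{eq:count}
 M\sim\frac{Q^\ell\theta^mH^{N+m}}{(N+m)!\,v_0^N\,w_1\cdots w_m}.
\end{equation}
In particular $\log(2^MM!)=o(MH)$.

\section{Arithmetic lower bound}\label{sec:arith}

\begin{lemma}\label{lem:arith}
We have
\[
 \frac1{d_L}\sum_{\tau\in\Sigma}\frac{\log|\tau\Delta|}{MH}\ge-E_{\rm ar},\qquad
 E_{\rm ar}=\frac2{\theta v_0}+\frac{c_1Q}{w_0}.
\]
\end{lemma}

\begin{proof}
We truncate the logarithm as in \cite[Lemma~6.1]{L}. Let $G_j$ be the sum of the terms of degree
less than $w_j/(\theta v_0)$ in the series $\log(1+t)$. Let $L_j$ be the least common multiple of
their denominators. Chebyshev's estimate gives $\log L_j\le2w_j/(\theta v_0)$.

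The substitution $u_j\mapsto u_j+\bq_j\cdot(G_j(t)-\log(1+t))$ adds to $u_j$ a series in $t$ of
weight at least $w_j/\theta$. It therefore acts on $\mathcal J(H)$. This action is unipotent,
because it changes each monomial by terms of lower degree in $u$. So $\Delta$ is unchanged if
$\log(1+t)$ is replaced by $G_j(t)$ in the $j$-th factor of \eqref{eq:entry}.

Let $D_1\ge1$ be a common denominator of the coordinates of $y$ on the basis of $\Z^\ell$. After the
replacement, the column $(h,\gamma)$ becomes integral on multiplication by
\[
 D_1^{\ell Q|h|}\prod_jL_j^{\gamma_j}\le\exp(HE_{\rm ar}),\qquad\text{where }c_1=\ell\log D_1 .
\]
The resulting determinant is a non-zero algebraic integer, and its norm is at least $1$ in
absolute value.
\end{proof}

\section{Analytic upper bound at every embedding}\label{sec:analytic}

Put $R=c_2Q$. Here $c_2\ge\max(2,\ell,c_0)$ is so large that, for every $Q\ge1$,
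\[
 \|\tau y(c)\|\le e^R\quad(c\in\mathcal B,\ \tau\in\Sigma),\qquad
 \|z_\tau(c)\|+1\le R/2\quad(\tau\in\Sigma_0,\ c\in U_\tau,\ \|c\|\le Q).
\]
For $\tau\in\Sigma_0$ the group $\Z^\ell/U_\tau$ has rank $\ell-g$. So $\mathcal B$ meets at most
$c_3Q^{\ell-g}$ cosets of $U_\tau$. Put
\[
 E_{\rm an}=\frac{2R}{w_0}+\frac{\log2}{v_0}+\frac{\log(2(N+2)R^2)}{w_1},\qquad
 \eta=c_3\bigl(3\nu v_0(N+m)\bigr)^NQ^{-g}\Bigl(\frac A\theta\Bigr)^m .
\]

\begin{proposition}\label{prop:upper}
For every $\tau\in\Sigma$,
\[
 \frac{\log|\tau\Delta|}{MH}\le1-\bar b+E_{\rm an}+o(1)-
 \begin{cases}\nu(A-\bar b-\eta)&\text{if }\tau\in\Sigma_0,\\0&\text{otherwise.}\end{cases}
\]
\end{proposition}

\begin{proof}
\emph{Scaling.} Put $\tilde\bq_j=e^{-w_j}\tau\bq_j$ and $\tilde\bp_j=e^{-w_j}\tau\bp_j$. These
vectors have norm at most $1$, by (S1). Let $\tilde\Delta$ be the minor formed with $\tau y$,
$\tilde\bq_j$ and $\tilde\bp_j$. The entry \eqref{eq:entry} is homogeneous of degree
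$\gamma_j-\beta_j$ in $(\bq_j,\bp_j)$. Therefore
\begin{equation}\label{eq:scale}
 |\tau\Delta|=\exp\Bigl(\sum_{\rm columns}w\cdot\gamma-\sum_{\rm rows}w\cdot\beta\Bigr)
 |\tilde\Delta|\le e^{MH(1-\bar b)}|\tilde\Delta| .
\end{equation}

\emph{Row identity.} If $\tau\notin\Sigma_0$, put $U_\tau=0$ and $z_\tau=0$. In each coset of
$U_\tau$ that meets $\mathcal B$, choose a representative in $\mathcal B$. Let $c^*$ be the
representative of $c$, and put
\[
 z_c=z_\tau(c-c^*),\qquad\epsilon_{c,j}=\tilde\bp_j\cdot(c-c^*)-\tilde\bq_j\cdot z_c .
\]
By (S2), $|\epsilon_{c,j}|\le Re^{-\nu w_j}$. For a column $P$ consider the entire function
\[
 F_{c^*,P}(z,u)=P\bigl(\tau y(c^*)e^z,\ (\tilde\bp_j\cdot c^*+\tilde\bq_j\cdot z+u_j)_j\bigr)
 =\sum_{\alpha,\delta}f_{c^*,\alpha,\delta}(P)\,z^\alpha u^\delta .
\]
Only indices with $w\cdot\delta\le H$ occur. The entry of $\tilde\Delta$ in row $(c,s,\beta)$ and
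column $P$ is $[t^su^\beta]F_{c^*,P}(z_c+\log(1+t),u+\epsilon_c)$, which equals
\begin{equation}\label{eq:row}
 \sum_\alpha\sum_{\delta\ge\beta}\binom\delta\beta\epsilon_c^{\delta-\beta}\,
 \Bigl([t^s]\bigl(z_c+\log(1+t)\bigr)^\alpha\Bigr)\,f_{c^*,\alpha,\delta}(P).
\end{equation}

\emph{Sizes.} For $\|z\|\le R$ and $\|u\|\le1$, the torus arguments of $P$ are at most $e^{2R}$ in
modulus, and the additive ones at most $(N+2)R$. Cauchy's inequality gives
\[
 |f_{c^*,\alpha,\delta}(P)|\le R^{-|\alpha|}
 \exp\Bigl(\frac{2RH}{w_0}+\frac{H\log((N+2)R)}{w_1}\Bigr).
\]
For $\|t\|\le\frac12$ we have $\|z_c+\log(1+t)\|\le R/2$. So the coefficient of $t^s$ in
\eqref{eq:row} is at most $2^{H/v_0}(R/2)^{|\alpha|}$ in modulus. Also
$|\binom\delta\beta\epsilon_c^{\delta-\beta}|\le(2R)^{H/w_1}e^{-\nu w\cdot(\delta-\beta)}$. Hence
the term $(\alpha,\delta)$ of \eqref{eq:row} is bounded by
\begin{equation}\label{eq:term}
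 e^{HE_{\rm an}}\,2^{-|\alpha|}\,e^{-\nu w\cdot(\delta-\beta)} .
\end{equation}
There are at most $(H+1)^m$ indices $\delta$. So every partial sum of \eqref{eq:row} is at most
$e^{H(E_{\rm an}+o(1))}$ in modulus. With \eqref{eq:scale}, this settles the case
$\tau\notin\Sigma_0$.

\emph{The gain at $\tau\in\Sigma_0$.} Split each row into a main part, formed by the terms with
$|\alpha|\le3\nu H$ and $w\cdot\delta\le AH$, and a remainder. We have
\[
 \sum_{|\alpha|>3\nu H}2^{-|\alpha|}\le2^{-3\nu H/2}\sum_\alpha2^{-|\alpha|/2}\le4^Ne^{-\nu H}.
\]
So, by \eqref{eq:term}, the entries of the remainder of row $(c,s,\beta)$ are bounded by
\[
 e^{H(E_{\rm an}+o(1))}\,e^{-\nu(AH-w\cdot\beta)} .
\]
All the main parts lie in the span of the vectors $(f_{c^*,\alpha,\delta}(P))_P$ with
$|\alpha|\le3\nu H$ and $w\cdot\delta\le AH$. By \eqref{eq:count}, the number of these vectors is at
most
\[
 (1+o(1))\,c_3Q^{\ell-g}(3\nu H)^N\frac{A^mH^m}{m!\,w_1\cdots w_m}\le(\eta+o(1))M .
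\]

Expand $\tilde\Delta$ by multilinearity into $2^M$ determinants. A non-zero one has at most
$(\eta+o(1))M$ main rows. The numbers $AH-w\cdot\beta$ lie in $(0,H]$, and their sum over all rows
is $MH(A-\bar b)$. Their sum over the remainder rows is thus at least $MH(A-\bar b-\eta-o(1))$.
Consequently
\[
 |\tilde\Delta|\le2^MM!\,\exp\Bigl(MH\bigl(E_{\rm an}-\nu(A-\bar b-\eta)+o(1)\bigr)\Bigr),
\]
and \eqref{eq:scale} gives the assertion.
\end{proof}

\section{Parameters and the end of the proof}\label{sec:end}

\begin{lemma}\label{lem:params}
If $1\le g\le\ell$ and $\nu_0>(N+\ell)/g$, then \eqref{eq:P} has a solution with $\theta$ rational
and $C>1$.
\end{lemma}

\begin{proof}
Put $\delta=g/(N+\ell)$, so that $1/\nu_0<\delta<1$. As $\theta\to1^-$, the quotient
$(\theta^{1-\delta}-\theta)/(1-\theta)$ tends to $\delta$. Choose a rational $\theta\in(0,1)$ for
which it exceeds $1/\nu_0$. Then choose $A\in(\theta,\theta^{1-\delta})$ so close to the right end
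point that $g_0>0$. Now $1<(A/\theta)^{1/g}<\theta^{-1/(N+\ell)}$, and any $C$ strictly between the
last two numbers will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:supply}]
Take the mean of Proposition~\ref{prop:upper} over $\Sigma$. Since $\nu|\Sigma_0|/d_L=\nu_0$,
Lemma~\ref{lem:arith} gives
\[
 \nu_0(A-\bar b)-(1-\bar b)\le E_{\rm ar}+E_{\rm an}+\nu_0\eta+o(1).
\]
The left side decreases as $\bar b$ grows, because $\nu_0>1$. As $\bar b\le\theta$, it is at least
$g_0$. Let $H\to\infty$, and insert $v_0=m$, $w_0=mQ$ and $R=c_2Q$. We obtain
\begin{equation}\label{eq:final}
 g_0\le\frac{2/\theta+c_1+2c_2+\log2}m
 +\nu_0c_3\bigl(3\nu m(N+m)\bigr)^N\frac{(A/\theta)^m}{\lfloor C^m\rfloor^g}
 +\frac{\log(2(N+2)R^2)}{w_1}.
\end{equation}
The number $g_0>0$ does not depend on $m$. The first two terms on the right tend to $0$ as
$m\to\infty$, the second because $A<C^g\theta$. Fix $m$ such that \eqref{eq:volume} holds and these
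two terms add up to less than $g_0/2$. This fixes $R$. Now select the approximations as in
Section~\ref{sec:construction}, with $w_1$ so large that the third term is less than $g_0/2$. Then
\eqref{eq:final} is false. This contradiction proves Theorem~\ref{thm:supply}, and with it
Theorems~\ref{thm:general} and~\ref{thm:main}.
\end{proof}

\section{Remarks}

\begin{remark}[Algebraic multiples of $\pi$]
For $\xi=\alpha\pi$ and $k=0$, all centers have torus part $1$, and their additive parts are the
multiples $fp_j$ of the numerators, with $f$ in a lattice of $L$. All the groups $U_\tau$ coincide,
and $N=\ell=g=d_L$. The embeddings differ only in the period $z_\tau(c)\in2\pi i\Z^N$ that serves as
a logarithm of $1$. This is why the degree of $\alpha$ has no effect on the exponent.
\end{remark}

\begin{remark}[What remains open]\label{rem:open}
A moving supply has $N+\ell$ integral unknowns and $g$ small linear forms at each embedding in
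$\Sigma_0$. So the bound of Theorem~\ref{thm:supply} is the one suggested by the box principle, and
we do not expect that it can be improved in general. For $\log a$ with $r(a)>0$, the vectors
$\bp_j$ lie in a fixed proper subspace, which reflects the fact that all conjugates share one
rational approximation. The determinant estimate makes no use of this, and we do not know how to
exploit it. These are heuristic comments only. The equality $\mu(\log a)=2$ for $r(a)>0$, already
for $a=(1+\sqrt5)/2$, is not settled here. Nor do we know whether the exponent of $h(a)$ in
\eqref{eq:main} can be kept bounded as $\eps\to0$.
\end{remark}

\begin{thebibliography}{OAI}

\bibitem[Ba]{Ba} A.~Baker, \emph{Transcendental Number Theory}, Cambridge University Press, 1975.

\bibitem[C]{C} G.~V.~Chudnovsky, \emph{Linear forms in logarithms of rational numbers: an
ineffective measure with the best possible exponent}, arXiv:2611.30820 (2026).

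\bibitem[CC]{CC} G.~V.~Chudnovsky and D.~V.~Chudnovsky, \emph{Linear forms in logarithms of
algebraic numbers and the rank of conjugate tuples}, arXiv:2611.39117 (2026).

\bibitem[G]{G} G.~V.~Chudnovsky, \emph{Logarithms of algebraic numbers: the irrationality exponent
and the rank of conjugate ratios}, arXiv:2611.35134 (2026).

\bibitem[L]{L} G.~V.~Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values,
quotients, and graded approximation}, arXiv:2610.28079 (2026).

\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.

\bibitem[LJZ]{LJZ} J.~Liu, K.~Jiang and P.~Zhang, \emph{Irrationality exponents of logarithms of
positive rational numbers}, arXiv:2610.10192 (2026).

\bibitem[OAI]{OAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint,
September 24, 2026, \texttt{github.com/openai/math}.

\bibitem[RV]{RV} M.~Ru and P.~Vojta, \emph{Schmidt's subspace theorem with moving targets},
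Invent.\ Math.\ \textbf{127} (1997), 51--65.

\bibitem[St]{St} N.~Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen
Hauptsatzes}, J.~Reine Angew.\ Math.\ \textbf{368} (1986), 134--141.

\bibitem[V]{V} P.~Vojta, \emph{Roth's theorem with moving targets}, Amer.\ J.\ Math.\
\textbf{118} (1996), 989--996.

\end{thebibliography}

\end{document}
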